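\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Lb}{\mathbb{L}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Oh}{\widehat{\mathcal{O}}}
\newcommand{\OC}{\mathcal{O}\mathbb{C}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Yc}{\mathcal{Y}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\gf}{\mathfrak{g}}
\newcommand{\Kb}{\bar{K}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Mat}{Mat}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
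\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{conjecture}[definition]{Conjecture}

\title{Arithmeticity of $p$-adic variations of Hodge structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove a $p$-adic counterpart of Simpson's non-abelian Hodge conjecture. A $\Qb_p$-local system on the geometric fibre of a smooth variety, whose Higgs bundle is a system of Hodge bundles, is fixed by an open subgroup of inertia. If it is absolutely irreducible, it is therefore de Rham. No rigidity is assumed, and the reduction of the variety is arbitrary. The proof rests on a non-linear version of a theorem of Sen.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A Higgs bundle $(E,\theta)$ is called a \emph{system of Hodge bundles} if it is graded, $E=\bigoplus_i E^i$, with $\theta(E^i)\subset E^{i-1}\otimes\Omega^1$. By \cite{Sim92}, a semisimple local system on a smooth projective complex variety underlies a polarisable complex variation of Hodge structure precisely when its Higgs bundle is of this form. The non-abelian Hodge conjecture of \cite{Sim97} predicts what happens in the presence of an integral structure.

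\begin{conjecture}[Simpson]\label{conj}
A $\Zb$-local system which underlies a polarisable variation of Hodge structure is of geometric origin.
\end{conjecture}

Rigid local systems are variations of Hodge structure, and this is what lies behind the expectation that they are motivic. Esnault and Groechenig \cite{EG20,EG23} confirmed arithmetic consequences of this expectation by constructing Frobenius and Fontaine--Laffaille structures on them. The decisive input is that rigid local systems are finite in number, so that any symmetry which permutes them has finite orbits. Such an argument says nothing about variations of Hodge structure which move. In this article we show that, over a $p$-adic field, the Hodge property alone produces the arithmetic structure.

Let $K$ be a complete discretely valued field of characteristic $0$ with algebraically closed residue field of characteristic $p>0$. The main example is the completed maximal unramified extension of a finite extension of $\Qb_p$, for which $G=\Gal(\Kb/K)$ is the inertia group. We write $C$ for the completion of $\Kb$. Let $\bar X/K$ be smooth, proper and geometrically connected, let $D$ be a strict normal crossings divisor, and put $X=\bar X\setminus D$. Local systems have coefficients in a finite extension $F$ of $\Qb_p$.

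The $p$-adic Simpson correspondence \cite{Fal05,LZ17,DLLZb} attaches to a logarithmic system of Hodge bundles $E$ on $\bar X_C$ a vector bundle $\Vc(E)$ over the completed structure sheaf $\Oh$ of the pro-Kummer \'etale site. It is recalled in Subsection~\ref{sub:functor}.

\begin{definition}
A local system $\Lb$ on $X_{\Kb}$ is a \emph{$p$-adic variation of Hodge structure} if $\Lb\otimes_{\Qb_p}\Oh\simeq\Vc(E)$ for a logarithmic system of Hodge bundles $E$ on $\bar X_C$. It is \emph{arithmetic} if it descends to $X_{K'}$ for a finite extension $K'/K$.
\end{definition}

\begin{theorem}[Main theorem]\label{thm:main}
Let $\Lb$ be a $p$-adic variation of Hodge structure on $X_{\Kb}$. Then $\Lb$ is arithmetic, and its system of Hodge bundles is defined over a finite extension of $K$. If $\End(\Lb)=F$, then after enlarging $K$ and $F$, it is the restriction of a de Rham local system on $X$.

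Conversely, an arithmetic local system with unipotent monodromy along $D$ is a $p$-adic variation of Hodge structure. An arbitrary local system is arithmetic if and only if it becomes a $p$-adic variation of Hodge structure on some finite \'etale cover.
\end{theorem}

The new assertion is the first one. That arithmetic local systems have graded Higgs bundles, and are de Rham up to a twist when $\End(\Lb)=F$, is due to Petrov \cite{Pet23}. Yang and Zuo \cite{YZ20} proposed the Galois action as the $p$-adic analogue of Simpson's $\mathbb C^*$-action, and showed that $\Vc(E)$ is Galois invariant \emph{provided that $E$ is defined over $K$}. This proviso is the difficulty. Systems of Hodge bundles have moduli, and most $C$-points of these moduli are transcendental over $K$. The theorem says that a transcendental point never admits a $\Qb_p$-structure.

We emphasise that Theorem~\ref{thm:main} is an analogue of Conjecture~\ref{conj}, in which the de Rham property takes the place of geometric origin. We do not construct families of varieties, and we prove no case of the complex conjecture.

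For extensions of $\Qb_p$ by itself, the theorem amounts to a consequence of Sen's theorem \cite{Sen73}: a $\Qb_p$-rational class of pure Hodge--Tate type spans a line which is stable under an open subgroup of inertia. Sen's proof combines the ramification theory of $p$-adic Lie extensions \cite{Sen72} with a trace estimate going back to Tate \cite{Tat67}. We borrow both ideas. However, the action of $G$ on local systems is not linear, and there is no Lie group to which his theorem could be applied. Our substitute is the tower of fields of moduli of $\Lb$ modulo $p^n$. It is not Galois, but any four consecutive steps form an abelian extension. This is enough to show that the tower either stops or becomes very ramified, and the Hodge property excludes the second case.

We give two applications. Deninger and Kamlesh \cite{DK25} single out the problem of finding the $p$-adic analogue of unitarity, that is, of characterising the representations with vanishing Higgs field. We solve it for $\Qb_p$-local systems.

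\begin{corollary}\label{cor:unitary}
Let $X$ be proper and let $\Lb$ be a local system on $X_{\Kb}$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\Lb\otimes_{\Qb_p}\Oh\simeq E\otimes\Oh$ for a vector bundle $E$ on $X_C$.
\item[(b)] For some finite $K'/K$ there is an alteration $Y\to X_{K'}$, with $Y$ geometrically connected and admitting a regular proper flat model $\Yc/\Oc_{K'}$, such that $\Lb|_{Y_{\Kb}}$ is the pullback of a local system on $\Yc$.
\end{enumerate}
\end{corollary}

The second application is global. In it, a Hodge-theoretic condition at a single place forces a local system to be defined over a number field.

\begin{corollary}\label{cor:global}
Let $p$ be a regular prime, or $p=2$, and let $K=W(\bar{\mathbb F}_p)[1/p]$. Fix $\bar\Qb\subset\Kb$. Let $\Lb$ be an absolutely irreducible local system on $\mathbb P^1_{\bar\Qb}\setminus\{0,1,\infty\}$ whose monodromy group is pro-$p$. Then $\Lb$ descends to a number field if and only if $\Lb_{\Kb}$ becomes a $p$-adic variation of Hodge structure on a finite \'etale cover.
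\end{corollary}

By \cite[Theorem 2]{Pet23}, the projectivisation of such a descent satisfies the hypotheses of the relative Fontaine--Mazur conjecture.

\begin{remark}
The inertia group cannot be replaced by the full Galois group of a finite extension of $\Qb_p$. On an elliptic curve with good ordinary reduction, the characters of the \'etale quotient of the Tate module are $p$-adic variations of Hodge structure. There are uncountably many of them, and those of infinite order have infinite orbits under Frobenius.
\end{remark}

\subsubsection*{Leitfaden}
Section~\ref{sec:ram} contains the ramification theory. In Section~\ref{sec:orbit} we attach a tower of fields to an arbitrary local system. In Section~\ref{sec:families} we place a $p$-adic variation of Hodge structure in a family of $\Oh$-bundles defined over $K$. These are combined in Section~\ref{sec:proof}, and the corollaries are deduced in Section~\ref{sec:app}.

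\section{Ramification-theoretic preliminaries}\label{sec:ram}

We normalise $|p|=p^{-1}$. For a finite extension $K'/K$ we denote by $G_{K'}$ its Galois group and by $e(K')$ its absolute ramification index. All finite extensions are totally ramified, and ramification groups carry the upper numbering. We use two classical facts.
\begin{enumerate}
\item[($\alpha$)] If $w\in C$ satisfies $|gw-w|\le\epsilon$ for all $g\in G_{K'}$, then there is $w'\in K'$ with $|w-w'|\le p^2\epsilon$ \cite{Ax70}.
\item[($\beta$)] Let $A$ be the group of a finite abelian extension of $K'$. Its breaks are integers. If $\sigma\in A^u$ for an integer $u\ge1$, then $\sigma^p\in A^{\min(pu,\,u+e(K'))}$ \cite{Ser61,Mar71}.
\end{enumerate}

\subsection{The case of a cyclic extension}

\begin{lemma}\label{lemma:trace}
Let $\psi\colon G_{K'}\to\Zb/p^4$ be a continuous surjection, cutting out an extension $K''/K'$ with group $A$. Assume that $A^{e}=A$, where $e=e(K')$. Then there is no $w\in C$ with
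$$gw-w\equiv\psi(g)\pmod{p^4\Oc_C}\qquad\text{for all }g\in G_{K'}.$$
\end{lemma}
\begin{proof}
By ($\beta$), we have $|A^u|\ge p^{4-j}$ for $u\le(j+1)e$ and $0\le j\le3$. The $p$-adic valuation of the different of $K''/K'$ is therefore
$$\frac1e\int_{-1}^\infty\Big(1-\frac1{|A^u|}\Big)\,du\ \ge\ \sum_{j=0}^3(1-p^{j-4})\ >\ 3.$$
Hence $\Tr(\Oc_{K''})\subset p^3\Oc_{K'}$.

Suppose that $w$ exists. It is fixed by $G_{K''}$ modulo $p^4$, so by ($\alpha$) it is congruent modulo $p^2$ to some $w'\in K''$. If $\psi(\sigma)=1$, then $\sigma w'-w'=1+p^2\xi$ with $\xi\in\Oc_{K''}$. Taking the trace gives $0=p^4+p^2\Tr(\xi)\in p^4+p^5\Oc_{K'}$, which is absurd.
\end{proof}

\subsection{The case of a tower}

\begin{definition}\label{defi:tower}
A \emph{tower of rank $d$} is a sequence $(G_n)_{n\ge n_0}$ of open subgroups of $G$, together with homomorphisms $\kappa_n\colon G_n\to(\Zb/p^4)^d$ such that
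$$\kappa_n^{-1}\big(p^j(\Zb/p^4)^d\big)=G_{n+j}\qquad\text{for }0\le j\le4.$$
\end{definition}

The $G_n$ are not required to be normal in $G_{n_0}$. The following statement is our non-linear version of Sen's theorem.

\begin{proposition}\label{prop:Sen}
Let $(G_n,\kappa_n)$ be a tower of rank $d$. Assume that for every large $n$ there is $w_n\in C^d$ such that
$$\kappa_n(g)\equiv gw_n-w_n\pmod{p^4\Oc_C^d}\qquad\text{for all }g\in G_n.$$
Then $G_n=G_{n_0}$ for all $n$.
\end{proposition}
\begin{proof}
By definition, $G_n/G_{n+4}$ is abelian, $[G_n:G_{n+1}]$ divides $p^d$, and
\begin{equation}\label{eqn:power}
\sigma\in G_n\setminus G_{n+1}\quad\Longrightarrow\quad\sigma^p\in G_{n+1}\setminus G_{n+2}.
\end{equation}
If the assertion fails, we thus have $G_n\ne G_{n+1}$ for all large $n$. We only consider such $n$.

Let $K_n$ be the fixed field of $G_n$ and $e_n=e(K_n)$. Let $u_n\ge1$ be the largest break of $K_{n+1}/K_n$, and $q$ the degree of this extension. Put $A=G_n/G_{n+2}$ and $A'=G_{n+1}/G_{n+2}$. We choose $\sigma\in A^{u_n}\setminus A'$. By \eqref{eqn:power} and ($\beta$),
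$$1\ne\sigma^p\in A^{u'}\cap A'=(A')^{\Psi(u')},\qquad u'=\min(pu_n,\,u_n+e_n),$$
where $\Psi$ is the Herbrand function of $K_{n+1}/K_n$. It satisfies $\Psi(u_n)\ge u_n$ and has slope $q$ to the right of $u_n$. Consequently
$$u_{n+1}\ge\Psi(u')\ge u_n+q\min\big((p-1)u_n,\,e_n\big).$$
Dividing by $e_{n+1}=qe_n$, we find that $\bar u_n=u_n/e_n$ satisfies
$$\bar u_{n+1}\ge p^{-d}\,\bar u_n+\min(\bar u_n,1).$$
So $\bar u_n$ grows geometrically as long as it is smaller than $1$, and it never drops below $1$ afterwards. Thus $u_n\ge e_n$ for all large $n$.

For such an $n$, the group $(G_n/G_{n+4})^{e_n}$ contains an element which is non-trivial in $G_n/G_{n+1}$. Some coordinate $\psi$ of $\kappa_n$ takes a unit value on it. This $\psi$ and the corresponding coordinate of $w_n$ contradict Lemma~\ref{lemma:trace}.
\end{proof}

\section{The Galois orbit of a local system}\label{sec:orbit}

We are free to replace $K$ by a finite extension, and we fix $x\in X(K)$. Then $\pi_1(X)=\Gamma\rtimes G$, where $\Gamma=\pi_1(X_{\Kb},x)$ is topologically finitely generated. After choosing a lattice and a basis, a local system $\Lb$ on $X_{\Kb}$ is a continuous homomorphism $\rho\colon\Gamma\to\GL_r(\Oc_F)$. Put $\gf=\Mat_r(\Oc_F)$. An element $\sigma=(g,k)$ of $G\times\GL_r(\Oc_F)$ acts on continuous functions $f\colon\Gamma\to\gf$ by
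$$(\sigma f)(\gamma)=k\,f(g^{-1}\gamma g)\,k^{-1}.$$

\subsection{Descent}

The following lemma is standard; compare \cite{Lit21}.

\begin{lemma}\label{lemma:descent}
The following are equivalent.
\begin{enumerate}
\item[(a)] $\Lb$ is arithmetic.
\item[(b)] The $G$-orbit of the isomorphism class of $\Lb$ is finite.
\item[(c)] The stabiliser of $\rho$ in $G\times\GL_r(\Oc_F)$ has open image in $G$.
\item[(d)] The pullback of $\Lb$ to some connected finite \'etale cover is arithmetic.
\end{enumerate}
\end{lemma}
\begin{proof}
Clearly (a) implies (b) and (d). Assume (b). A local system has countably many lattices, so the closed subgroup of $G$ appearing in (c) has countable index. By Baire's theorem it is open.

Assume (c). An open subgroup of $G$ has cohomological dimension at most $1$, and is therefore a projective profinite group. So the projection from the stabiliser has a continuous section $g\mapsto(g,k(g))$. Then $\gamma g\mapsto\rho(\gamma)k(g)$ is a descent of $\Lb$.

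Assume (d), and let $\pi$ be the cover. Then $\pi_*\pi^*\Lb$ is arithmetic and has $\Lb$ as a direct summand. By the Krull--Schmidt theorem it has finitely many direct summands up to isomorphism, whence (b).
\end{proof}

\subsection{The congruence tower}

Let $\Gamma$ act on $\gf$ by conjugation through $\rho$. We denote by $Z$ the module of continuous $1$-cocycles with values in $\gf$, and we write $d\xi=\rho\xi\rho^{-1}-\xi$. Put
$$B=Z\cap d(\gf[1/p]),\qquad H=Z/B.$$
Then $H$ is a lattice in $H^1(\Gamma,\gf[1/p])$. We fix a basis, $H\simeq\Zb_p^d$.

We also fix an integer $b\ge0$ with the following two properties:
\begin{enumerate}
\item[(i)] $p^bB\subset d\gf$;
\item[(ii)] for $n\ge b$, every cocycle with values in $\gf/p^n$ is congruent modulo $p^{n-b}$ to an element of $Z$.
\end{enumerate}
To see that (ii) can be achieved, identify a cocycle with its values on $N$ topological generators of $\Gamma$. The cocycles modulo $p^n$ are then the solutions modulo $p^n$ of a system of $\Zb_p$-linear equations on $\gf^N$ which does not depend on $n$. The claim follows from the theorem on elementary divisors.

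\begin{definition}
A subgroup $\Gc=G'\times(1+p^a\gf)$, with $G'\subset G$ open and $a\ge4$, is called \emph{small} if $\sigma z\equiv z\pmod{p^4}$ for all $\sigma\in\Gc$ and $z\in Z$.
\end{definition}

As $Z$ is finitely generated, the small subgroups form a basis of neighbourhoods of the identity. Fix one of them and put $n_0=a+b$. For $n\ge n_0$, let $\Gc_n\subset\Gc$ be the stabiliser of $\rho$ modulo $p^n$, and let $G_n$ be its image in $G$. For $\sigma\in\Gc_n$ we write
$$\sigma\rho=(1+u_\sigma)\rho.$$
Then $p^{-n}u_\sigma$ is a cocycle modulo $p^n$. By (ii) we can choose $z_\sigma\in Z$ with
\begin{equation}\label{eqn:z}
p^{-n}u_\sigma\equiv z_\sigma\pmod{p^{n-b}}.
\end{equation}
The class of $z_\sigma$ in $Z/p^4Z$ does not depend on this choice.

\begin{lemma}\label{lemma:tower}
The class of $z_\sigma$ in $H/p^4H$ only depends on the image $g$ of $\sigma$ in $G_n$. If we denote it by $\kappa_n(g)$, then $(G_n,\kappa_n)$ is a tower of rank $d$.
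\end{lemma}
\begin{proof}
We have $\sigma'\sigma\rho=(1+\sigma'u_\sigma)(1+u_{\sigma'})\rho$. Since $\Gc$ is small and $n\ge4$, the map $\sigma\mapsto z_\sigma$ is a homomorphism $\Gc_n\to Z/p^4Z$. The pre-image of $p^jZ$ is $\Gc_{n+j}$ for $0\le j\le4$.

It remains to check that the elements of the form $\sigma=(1,k)$ in $\Gc_n$ have image exactly $B/p^4B$. For such an element,
$$u_\sigma=-(dk)\,(\rho k\rho^{-1})^{-1}.$$
So $(1,k)$ lies in $\Gc_n$ if and only if $dk\equiv0\pmod{p^n}$. In that case $z_\sigma\equiv-p^{-n}dk\pmod{p^4}$, and the right-hand side belongs to $B$. Conversely, by (i) every element of $B$ is of the form $d\xi$ with $\xi\in p^{-b}\gf$. It is obtained from $k=1-p^n\xi$, which lies in $1+p^a\gf$ as $n\ge a+b$.
\end{proof}

\section{Families of systems of Hodge bundles}\label{sec:families}

\subsection{The $p$-adic Simpson functor}\label{sub:functor}

Let $\Xc$ be the log adic space attached to $(\bar X,D)$, and write $\Omega=\Omega^1_{\bar X}(\log D)$. We work on the pro-Kummer \'etale site of $\Xc$. For $D=\emptyset$, this is the pro-\'etale site of \cite{Sch13}. As usual, $\Xc_C$ is regarded as the object $\varprojlim\Xc_{K'}$, and $\nu$ is the projection from the site localised at this object to the analytic site of $\Xc_C$. The Kummer \'etale fundamental group of $\Xc$ is $\pi_1(X)$, so that local systems on $X_{\Kb}$ extend to $\Xc_C$. We need the following results.
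\begin{enumerate}
\item For a $\Qb_p$-local system $\mathbb M$ on $X_{\Kb}$, the natural map
$$H^i(\Xc_{C,\text{k\'et}},\mathbb M)\otimes_{\Qb_p}C\to H^i(\Xc_C,\mathbb M\otimes\Oh)$$
is an isomorphism of finite-dimensional spaces. This is the primitive comparison theorem \cite[Theorem 6.2.1]{DLLZa}, after passing to the limit.
\item There is a sheaf of $\Oh$-algebras $\OC$, with a Higgs field $\Theta\colon\OC\to\OC\otimes\Omega(-1)$, such that $\nu_*\OC=\Oc_{\Xc_C}$. On an affinoid with toric chart $T_1,\dots,T_m$, after adjoining compatible roots of unity and roots of the $T_i$, one has
$$\OC=\Oh[W_1,\dots,W_m],\qquad\Theta=\sum_i\frac{\partial}{\partial W_i}\,d\log T_i.$$
See \cite[Sections 2.3 and 3.2]{DLLZb}.
\end{enumerate}

For a vector bundle $E$ on $\bar X_C$ with a nilpotent Higgs field $\theta\colon E\to E\otimes\Omega(-1)$, we put
$$\Vc(E)=(E\otimes\OC)^{\theta+\Theta=0}.$$
In a chart, write $\theta=\sum_i\theta_i\,d\log T_i$. The finite sum $\exp(-\sum_i\theta_iW_i)$ then identifies $E\otimes\Oh$ with $\Vc(E)$. It follows that $\Vc$ is exact and that $\Vc(E)\otimes\OC=E\otimes\OC$. Applying $\nu_*$ recovers $(E,\theta)$, so $\Vc$ is fully faithful.

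If $E=\bigoplus E^i$ is a system of Hodge bundles, with Higgs field valued in $\Omega$, then $\bigoplus E^i(-i)$ has a Higgs field valued in $\Omega(-1)$. We write $\Vc(E)$ for its image under $\Vc$. No generator of $\Zb_p(1)$ has to be chosen here. Hence the construction makes sense over $K$, and this is the only way in which we use the grading.

\subsection{An effectively parametrised family}

\begin{lemma}\label{lemma:family}
Let $E$ be a logarithmic system of Hodge bundles on $\bar X_C$. There are a smooth $\Kb$-variety $S$, a family $\mathbb E$ of logarithmic systems of Hodge bundles on $\bar X_{\Kb}\times S$, and a point $y\in S(C)$ with $\mathbb E_y\simeq E$, such that the following holds. For every non-zero tangent vector at $y$, the induced self-extension of $E$ does not split as an extension of Higgs bundles.
\end{lemma}
\begin{proof}
Logarithmic systems of Hodge bundles form an algebraic stack, locally of finite type over $\Kb$ and with affine diagonal. Consider the reduced closure of the point of this stack defined by $E$. By \cite[Tag 06RC]{StPr}, a dense open substack $\mathcal N$ of it is a gerbe over an algebraic space $N$. After shrinking, we may take $N$ to be a smooth variety.

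Choose a non-empty variety $S$, \'etale over $N$, over which the gerbe has a section. This section is the family $\mathbb E$. The image of $E$ in $N(C)$ lies over the generic point, so it lifts to $y\in S(C)$. Two objects of a gerbe over the same $C$-point are isomorphic, so $\mathbb E_y\simeq E$.

Suppose that the extension attached to a tangent vector at $y$ splits. The degree zero component of a splitting is a graded splitting. So the first order deformation is constant in $\mathcal N$, and the vector has zero image in the tangent space of $N$. As $S\to N$ is \'etale, the vector is zero.
\end{proof}

\subsection{Cocycles}

Let $\widetilde\Xc\to\Xc$ be the pro-finite Kummer \'etale cover corresponding to the subgroup $G\subset\Gamma\rtimes G$. Its base change to $C$ is the universal cover. Let $\Uc\to\Xc$ be a quasi-compact and quasi-separated covering which factors through $\widetilde\Xc$. We put
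$$A^0=\Oh(\Uc_C),\qquad A^1=\Oh\big((\Uc\times_\Xc\Uc)_C\big),$$
and denote by $p_1^*,p_2^*\colon A^0\to A^1$ the two pullbacks. These rings are Banach $C$-algebras, with the norm defined by $\Oh^+$. The group $G$ acts on them by semilinear isometries. The action is continuous, since a section of $\Oc^+/p^n$ on a quasi-compact and quasi-separated object is defined over a finite extension of $K$.

Put $R=r[F:\Qb_p]$ and embed $\gf$ in $\Mat_R(\Zb_p)$. A rank $R$ vector bundle over $\Oh$, with a basis on $\Uc_C$, is described by a \v Cech cocycle $c\in\GL_R(A^1)$. A change of basis $h\in\GL_R(A^0)$ replaces it by
$$h\cdot c=p_1^*h\;c\;p_2^*h^{-1}.$$
The natural map $(\Uc\times_\Xc\Uc)_C\to\Gamma$ is $G$-equivariant. It allows us to view continuous functions $\Gamma\to\gf$ as elements of $\Mat_R(A^1)$ of norm at most $1$, compatibly with the action of $G$. In this way $\rho$ is a cocycle for $\Lc=\Lb\otimes_{\Qb_p}\Oh$.

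The first differential of the \v Cech complex of $\mathcal End(\Lc)$ is
$$d\colon\Mat_R(A^0)\to\Mat_R(A^1),\qquad da=\rho\,p_2^*a\,\rho^{-1}-p_1^*a.$$
The \v Cech cohomology group $\check H^1$ injects into $H^1(\Xc_C,\mathcal End(\Lc))$. By (1), it is finite-dimensional, and the map $H\otimes_{\Zb_p}C\to\check H^1$ is injective. For the latter we use that $\gf[1/p]$ is a $\Gamma$-equivariant direct summand of $\Mat_R(\Qb_p)$.

The image of $d$ has finite codimension in the Banach space of cocycles. By the open mapping theorem it is closed. Thus
$$Q=\Mat_R(A^1)/\operatorname{im}(d)$$
is a Banach space containing $\check H^1$. We denote the projection to $Q$ by $u\mapsto\bar u$.

\begin{proposition}\label{prop:cocycle}
Assume that $\Lc\simeq\Vc(E)$ for a system of Hodge bundles $E$. After a finite extension of $K$, one can find $\Uc$ as above, a power series $c(t)$ in $t=(t_1,\dots,t_s)$, a point $y\in\Oc_C^s$ and $h\in\GL_R(A^0)$ with the following properties.
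\begin{enumerate}
\item[(a)] The coefficients of $c(t)$ are $G$-invariant elements of $\Mat_R(A^1)$ which tend to zero. Its values on $\Oc_C^s$ are cocycles.
\item[(b)] We have $\rho=h\cdot c(y)$.
\item[(c)] Let $J\colon C^s\to\Mat_R(A^1)$ be the derivative at $y$ of $t\mapsto(h\cdot c(t))\rho^{-1}$. Then $\bar J\colon C^s\to\check H^1$ is injective.
\item[(d)] $E$ is the fibre at $y$ of a family over the unit polydisc defined over $K$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $(S,\mathbb E,y)$ as in Lemma~\ref{lemma:family}. In the following we repeatedly enlarge $K$. As $\Kb$ is dense in $C$, the point $y$ has arbitrarily small neighbourhoods $\mathbb B$ in $S^{\rm an}$ which are closed polydiscs defined over finite extensions of $K$. For the same reason, we can cover $\Xc$ by finitely many affinoids $U_\alpha$ over $K$, with toric charts, such that the $E^i$ are free on $U_{\alpha,C}$.

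We approximate bases of these free modules by sections of $\mathbb E^i$ on $U_\alpha\times\mathbb B$ defined over $\Kb$. Since $U_\alpha$ is quasi-compact, these sections are bases once $\mathbb B$ is small enough. Let $t$ be coordinates identifying $\mathbb B$ with the unit polydisc. This gives (d).

Let $\Uc$ be the fibre product of $\widetilde\Xc$ with the disjoint union of the covers of the $U_\alpha$ appearing in (2). It is an object defined over $K$, on which $\Zb_p(1)$ is trivialised. Applying $\exp(-\sum_i\theta_iW_i)$ to our bases gives bases of all the $\Vc(\mathbb E_t)$ on $\Uc_C$.

The resulting cocycle $c(t)$ is built by finitely many ring operations from the transition matrices of the $\mathbb E^i$, the matrices of the Higgs field, and the sections on $\Uc\times_\Xc\Uc$ which compare the variables $W_i$ and the trivialisations of $\Zb_p(1)$. Its entries therefore lie in $\Oh(\Uc\times_\Xc\Uc)\langle t\rangle$. This proves (a). The isomorphism $\Lc\simeq\Vc(E)$ provides $h$ as in (b).

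For $\tau\in C^s$, the class $\bar J\tau$ is, up to sign, the class of the image under $\Vc$ of the self-extension of $E$ attached to $\tau$. Since $\Vc$ is fully faithful, (c) follows from Lemma~\ref{lemma:family}.
\end{proof}

\section{A ramification-theoretic proof of arithmeticity}\label{sec:proof}

\subsection{The congruence classes are coboundaries}

We keep the assumptions and notation of Proposition~\ref{prop:cocycle}. The idea is to compare the motion of $\rho$ under $G$ with the motion of $y$. The former has $\Zb_p$-coefficients, and the latter is a coboundary in $C^s$.

\begin{proposition}\label{prop:coboundary}
There is a small subgroup $\Gc$ whose tower $(G_n,\kappa_n)$ satisfies the hypothesis of Proposition~\ref{prop:Sen}. Moreover, there is a constant $M$ such that $|gy-y|\le Mp^{-n}$ for all $n\ge n_0$ and $g\in G_n$.
\end{proposition}
\begin{proof}
We first fix the constants. Extend the coordinate functions of $H$ to $C$-linear forms $\lambda_1,\dots,\lambda_d$ on $\check H^1$. Put $\ell_j=\lambda_j\circ\bar J$, which we view as a row vector with entries in $C$. For $\tau\in\Oc_C^s$ put
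$$v(\tau)=\big(h\cdot c(y+\tau)\big)\rho^{-1}-1.$$
By Proposition~\ref{prop:cocycle}, there is $M\ge1$ such that all $\lambda_j$ have norm at most $M$ and
\begin{equation}\label{eqn:M}
|v(\tau)|\le M|\tau|,\qquad|v(\tau)-J\tau|\le M|\tau|^2,\qquad|\bar J\tau|\ge M^{-1}|\tau|.
\end{equation}
Put $\eta=p^{-6}M^{-3}$. For $\sigma=(g,k)$ let $a_\sigma=k\,g(h)\,h^{-1}\in\GL_R(A^0)$. By continuity, we can choose a small subgroup $\Gc$ such that for all $\sigma\in\Gc$,
\begin{equation}\label{eqn:eta}
|a_\sigma-1|\le\eta,\qquad|gy-y|\le\eta,\qquad|g\ell_j-\ell_j|\le\eta.
\end{equation}

Let $n\ge n_0$ and $\sigma=(g,k)\in\Gc_n$. We abbreviate $\tau=gy-y$, $u=u_\sigma$, $v=v(\tau)$ and $a=a_\sigma$. The coefficients of $c(t)$ are $G$-invariant, so $g(c(y))=c(gy)$. Applying $\sigma$ to the identity $\rho=h\cdot c(y)$, we obtain
$$\sigma\rho=a\cdot\big(h\cdot c(gy)\big).$$
With $a_1=p_1^*a$ and $a_2=\rho\,p_2^*a\,\rho^{-1}$, this reads $(1+u)a_2=a_1(1+v)$. As $da=a_2-a_1$, we deduce
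$$v-u-da=(1-a_1)v+u(a_2-1).$$
We pass to the quotient $Q$. By \eqref{eqn:M} and \eqref{eqn:eta},
\begin{equation}\label{eqn:compare}
|\bar u-\bar J\tau|\le\max\big(\eta|u|,\ M\eta|\tau|\big).
\end{equation}
In particular $M^{-1}|\tau|\le\max(|u|,M\eta|\tau|)$. Since $M\eta<M^{-1}$, it follows that
$$|gy-y|=|\tau|\le M|u|\le Mp^{-n}.$$
This is the second assertion.

We substitute this bound in \eqref{eqn:compare}, divide by the scalar $p^n$, use \eqref{eqn:z}, and apply $\lambda_j$. The result is
\begin{equation}\label{eqn:linear}
\Big|\lambda_j(z_\sigma)-\ell_j\Big(\frac{gy-y}{p^n}\Big)\Big|\le\max\big(M^3\eta,\ Mp^{b-n}\big).
\end{equation}
The right-hand side is at most $p^{-4}$ for large $n$.

By the second assertion and ($\alpha$), we can write $y=y_n+p^nw$, where $y_n$ is fixed by $G_n$ and $|w|\le p^2M$. Thus $(gy-y)/p^n=gw-w$ for $g\in G_n$. By \eqref{eqn:eta},
$$\big|\ell_j(gw-w)-(g-1)\big(\ell_j(w)\big)\big|=\big|(\ell_j-g\ell_j)(gw)\big|\le p^2M\eta\le p^{-4}.$$
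Together with \eqref{eqn:linear}, this shows that $w_n=(\ell_1(w),\dots,\ell_d(w))$ satisfies $\kappa_n(g)\equiv gw_n-w_n\pmod{p^4}$ for all $g\in G_n$.
\end{proof}

\subsection{Conclusion}\label{sub:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Lb$ be a $p$-adic variation of Hodge structure. By Lemma~\ref{lemma:tower} and Propositions~\ref{prop:coboundary} and~\ref{prop:Sen}, we have $G_n=G_{n_0}$ for all $n$. The compact groups $\Gc_n$ all surject onto $G_{n_0}$, hence so does their intersection. This intersection stabilises $\rho$. By Lemma~\ref{lemma:descent}, $\Lb$ is arithmetic.

The second assertion of Proposition~\ref{prop:coboundary} shows that $y$ is fixed by $G_{n_0}$. So $E$ is defined over a finite extension of $K$.

By \cite[Theorem 1]{Pet23}, a $\bar\Qb_p$-local system on $X$ whose restriction to $X_{\Kb}$ has only scalar endomorphisms is de Rham after a twist by a character of $G$. Such a twist does not change the restriction to $X_{\Kb}$. This proves the first part.

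For the converse we recall Petrov's argument. Let $\Lb$ be defined on $X$, with unipotent geometric monodromy along $D$. By \cite[Theorems 3.2.4 and 3.2.12]{DLLZb}, the sheaf $\Hc=\nu_*(\Lb\otimes\OC)$ is a Galois-equivariant logarithmic Higgs bundle, and $\Lb\mapsto\Hc$ is a tensor functor on such local systems. The natural map $\Hc\otimes\OC\to\Lb\otimes\OC$ is a morphism of tensor functors on a rigid category, and hence an isomorphism.

The Sen operator $\phi$ of \cite[Proposition 3.2]{Pet23} is a linear endomorphism of $\Hc$. Its characteristic polynomial is constant, as $\bar X$ is proper. Since the Higgs field is equivariant with values in $\Omega(-1)$, it shifts the generalised eigenbundles of $\phi$ by one. Choosing an origin in each class of eigenvalues modulo $\Zb$ makes $\Hc$ a system of Hodge bundles, and $\Lb\otimes\Oh\simeq\Vc(\Hc)$.

Finally, let $\Lb$ be arbitrary. If it becomes a $p$-adic variation of Hodge structure on a finite \'etale cover, then it is arithmetic by the first part and Lemma~\ref{lemma:descent}. If it is arithmetic, we pass to a cover on which $\rho\equiv1\pmod{p^2}$, and choose a good compactification of this cover. The local monodromies are quasi-unipotent by Grothendieck's monodromy theorem. Being congruent to $1$ modulo $p^2$, they are unipotent, and the previous case applies.
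\end{proof}

\section{Applications}\label{sec:app}

\subsection{Vanishing Higgs fields}

We use Sen's theorem in its linear form \cite[Theorem 11]{Sen80}. For a $\Qb_p$-representation $V$ of $G$, the Lie algebra of the image is the smallest $\Qb_p$-subspace of $\End(V)$ whose $C$-span contains the Sen operator. We also use that the formation of $\Hc$ commutes with pullback \cite[Theorem 2.1]{LZ17}. In particular, the fibre of $\phi$ at a closed point is the Sen operator of the stalk.

\begin{proof}[Proof of Corollary~\ref{cor:unitary}]
Assume (a). By Theorem~\ref{thm:main} we may assume that $\Lb$ descends to $X$. As $\Vc$ is fully faithful, the Higgs field of $\Hc$ vanishes. So $\phi$ is an endomorphism of the Higgs bundle $\Hc$. By (1), it is an element of $\End(\Lc)=\End_{\Qb_p}(\Lb)\otimes C$, where $\End_{\Qb_p}(\Lb)$ denotes the geometric endomorphisms of the underlying $\Qb_p$-local system.

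By Sen's theorem, an open subgroup of $G$ acts on $\Lb_x$ by matrices commuting with $\rho(\Gamma)$. After enlarging $K$, we thus have $(g,1)\rho=\rho$ for all $g\in G$. So there is a second descent, for which $G$ acts trivially on $\Lb_x$. Its operator $\phi$ is again an element of $\End_{\Qb_p}(\Lb)\otimes C$, and it vanishes at $x$. Hence it is zero. Applying Sen's theorem once more, we see that the Galois group of every closed point of $X$ acts on the stalk through a finite quotient.

Let $X'\to X$ be a connected finite \'etale cover on which this descent is trivial modulo $p^2$. The group $1+p^2\gf$ is torsion-free, so the local system is trivial at every closed point of $X'$. By \cite[Theorem 6.5]{dJ96}, over a finite extension $K'$ there is a geometrically connected alteration $Y$ of a component of $X'_{K'}$ with a regular proper flat model $\Yc$.

By \cite[Proposition 4.1]{KS10}, a finite \'etale cover of a dense open subscheme of a regular pure-dimensional excellent scheme extends to a finite \'etale cover of the whole scheme, provided that it does so on the normalisation of every curve meeting the open subscheme. The curves in $\Yc$ which meet $Y$ are the closures of the closed points of $Y$. On these, the covers defined by $\Lb$ are trivial. This proves (b).

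Assume (b). The image of $\pi_1(Y_{\Kb})$ in $\Gamma$ is open, and $\Lb$ is arithmetic on the corresponding cover. By Lemma~\ref{lemma:descent}, $\Lb$ is arithmetic, so $\Lc\simeq\Vc(\Hc)$. On $Y_C$, the sheaf $\Lc$ is the pullback of a vector bundle: this follows from \'etale descent on $\Yc$ modulo $p^n$ for all $n$. Hence the Higgs field of $\Hc$ vanishes after pullback to $Y_C$. As $Y\to X_{K'}$ is generically \'etale, it vanishes, and $\Lc\simeq\Hc\otimes\Oh$.
\end{proof}

\subsection{Descent to number fields}

\begin{proof}[Proof of Corollary~\ref{cor:global}]
If $\Lb$ descends to a number field, then $\Lb_{\Kb}$ is arithmetic, and Theorem~\ref{thm:main} applies. Conversely, assume the Hodge condition. By Theorem~\ref{thm:main}, the orbit of $\Lb$ under an inertia group at $p$ is finite.

Put $k_0=\Qb(\mu_p)$ for odd $p$, and $k_0=\Qb(i)$ for $p=2$. Let $\Pi$ be the Galois group of the maximal pro-$p$ extension of $k_0$ unramified outside $p$. The outer action of $G_{k_0}$ on the pro-$p$ completion of $\Gamma$ factors through $\Pi$ \cite{Iha86}. So does its action on the isomorphism classes of local systems with pro-$p$ monodromy.

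The inertia group at $p$ is all of $\Pi$, by the following well-known argument. Otherwise it lies in a normal subgroup of index $p$. The field $k_0$ is totally imaginary and has a single prime above $p$, so we obtain an everywhere unramified cyclic extension of $k_0$ of degree $p$. This is impossible, as $p$ does not divide the class number of $k_0$.

Hence the $G_{k_0}$-orbit of $\Lb$ is finite. We choose a rational base point. As in Lemma~\ref{lemma:descent}, the stabiliser of $\rho$ has open image in $G_{k_0}$. Since $\Lb$ is absolutely irreducible, the matrix $k$ in a stabilising pair $(g,k)$ is determined by $g$ up to a scalar. For $g$ in a sufficiently small open subgroup, there is a unique choice $k(g)$ which is close to $1$ and has determinant $1$. It depends continuously and multiplicatively on $g$, and $\gamma g\mapsto\rho(\gamma)k(g)$ is the required descent.
\end{proof}

\end{document}
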